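# Sharp symbolic extensions of $C^r$ maps in finite and infinite dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $C^r$ self-map of a closed manifold, $r>1$, has a symbolic extension whose entropy function is $h+\Sigma^+/(r-1)$, where $\Sigma^+$ is the sum of the positive Lyapunov exponents. This settles the quantitative conjecture of Downarowicz and Newhouse, Burguet's conjecture on the semicontinuity of entropy, and Burguet's question on tail entropy. In arbitrary dimension these bounds were known only for $r\le 2$. The symbolic extension theorem also holds on compact invariant sets of Banach space maps with quasi-compact derivative. In particular, attractors of smooth delay equations and of the two-dimensional Navier–Stokes equations have principal symbolic extensions and measures of maximal entropy.

## 1. Introduction

A *symbolic extension* of a continuous surjection $f$ of a compact metric space $K$ is a two-sided subshift $Y$ on a finite alphabet, together with a factor map $\pi:Y\to K$. For an invariant probability measure $\mu$ of $f$, put
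$$h^\pi(\mu)=\max\{h(\xi):\xi\text{ is shift-invariant},\ \pi_*\xi=\mu\}.$$
The extension is *principal* if $h^\pi=h$. We write $h_{\rm sex}(f)$ for the infimum of the topological entropies of symbolic extensions, and $h^*(f)$ for Misiurewicz's tail entropy. A non-surjective self-map of a manifold $M$ is understood to be restricted to $K=\bigcap_n f^n(M)$, which carries all invariant measures.

### 1.1. The problems and previous results

Let $f$ be a $C^r$ self-map of a closed manifold $M$. Let $\Sigma^+(\mu)$ be the integral of the sum of the positive Lyapunov exponents, and put
$$R(f)=\lim_n\tfrac1n\log^+\sup_x\|Df^n(x)\|,\qquad \Lambda(f)=\lim_n\tfrac1n\log^+\sup_x\max_j\|\wedge^jDf^n(x)\|.$$
Then $\Sigma^+\le\Lambda(f)\le \dim M\cdot R(f)$. We consider three problems.

1. **Downarowicz–Newhouse** [DN, Conjecture 1.2]: $h_{\rm sex}(f)\le \frac{r}{r-1}\dim M\cdot R(f)$.
2. **Burguet's conjecture** [B11], in the form recalled in [PE]: if $\mu_n\to\mu$, then
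$$\limsup_n h(\mu_n)-h(\mu)\le\frac1{r-1}\limsup_n\big(\Sigma^+(\mu)-\Sigma^+(\mu_n)\big).\tag{1}$$
3. **Burguet's question** [B12, §3]: can Buzzi's bound $h^*(f)\le \dim M\cdot R(f)/r$ be improved to $h^*(f)\le\Lambda(f)/r$?

For $C^\infty$ maps of manifolds, Yomdin's theory [Y] gives upper semicontinuity of entropy (Newhouse [N]), vanishing tail entropy (Buzzi [Bu]) and principal symbolic extensions (Boyle–Fiebig–Fiebig [BFF]).

For finite $r$, the constant $1/(r-1)$ was obtained in dimension one by Downarowicz and Maass [DM], for local diffeomorphisms of surfaces by Burguet [B11, B12], and for three-dimensional diffeomorphisms by Burguet and Liao [BL]. For general surface maps, [B12] gives $2/(r-1)$.

The best result in arbitrary dimension is due to Luo and Yang [LY]. They proved that a $C^{1,\alpha}$ map, $0<\alpha\le1$, has a symbolic extension with $h^\pi=h+\Sigma^+/\alpha$. This settles existence, and gives the conjectured bounds for $r\le2$. For $r>2$ it gives the constant $1$ instead of $1/(r-1)$.

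All these results are finite-dimensional. I know of no earlier general version in infinite dimension, even for $C^\infty$ maps.

### 1.2. New results

Write $r=r_0+\alpha$, with $r_0\ge1$ an integer and $0<\alpha\le1$. A map is $C^r$ if it has $r_0$ continuous Fréchet derivatives and the last is locally $\alpha$-Hölder. For integer $r$ this includes the usual $C^r$ maps.

Throughout, $E$ is a real Banach space, $U\subset E$ is open, $f:U\to E$ is $C^r$, and $K\subset U$ is a nonempty compact set with $f(K)=K$. We assume:

**(Q)** There are $p_0\ge1$ and $\theta<1$ such that, for each $x\in K$, the image of the unit ball under $Df^{p_0}(x)$ is covered by finitely many balls of radius $\theta$.

This is automatic in finite dimension. It also holds if $Df^{p_0}(x)$ is a compact operator plus a uniform strict contraction. No injectivity or hyperbolicity is assumed. Section 3 defines $\Sigma^+$ and $\Lambda$ in this setting by the usual volume growth rates.

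**Theorem A.** *The system $(K,f)$ has a symbolic extension with*
$$h^\pi(\mu)=h(\mu)+\frac{\Sigma^+(\mu)}{r-1}\qquad\text{for every invariant }\mu.$$
*This function is upper semicontinuous, so (1) holds. Moreover $h^*(f|_K)\le\Lambda(f)/(r-1)$.*

**Theorem B.** *For every $r>1$ and every $C^r$ self-map of a closed manifold, the conclusions of Theorem A hold, and*
$$h_{\rm sex}(f)\le h_{\rm top}(f)+\frac{\Lambda(f)}{r-1}\le\frac r{r-1}\dim M\cdot R(f),\qquad h^*(f)\le\frac{\Lambda(f)}r .$$

Thus all three problems have affirmative answers. The constant $1/(r-1)$ cannot be lowered: the surface examples of [DN] have a periodic measure $\mu$ with $h^\pi(\mu)\ge\Sigma^+(\mu)/(r-1)>0$ for every $\pi$ (see [B12, §3]).

**Theorem C.** *If $f$ is $C^\infty$ and satisfies (Q), then $(K,f)$ has zero tail entropy and a principal symbolic extension. Its entropy function is upper semicontinuous, and every continuous potential has an equilibrium state. This applies to:*

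* *(a) the time-$\tau$ map on any compact invariant set of a delay equation $\dot x(t)=\Phi(x_t)$, where $\Phi$ is $C^\infty$ on an open subset of $C([-\tau,0];\mathbb R^n)$;*
* *(b) the time-one map on the global attractor of the mean-zero Navier–Stokes equations on $\mathbb T^2$, for any positive viscosity and any time-independent mean-zero force in $L^2$.*

### 1.3. Method

We start from the construction of symbolic models for delay systems by Pola, Pepe, Di Benedetto and Tabuada [PPDT]. They replace infinite-dimensional states by a finite net and round the inputs to a lattice. Incremental input-to-state stability then prevents the rounding errors from accumulating.

A chaotic map is not incrementally stable. Near any orbit, however, a high iterate is an incrementally stable control system closed by a feedback of bounded rank. We quantize the open-loop system as in [PPDT], and count the input words that are compatible with the feedback.

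The count is governed by the approximate solutions of the linearized orbit equation. The use of the small singular values of this equation across scales is due to Luo and Yang, and Proposition 4 is a Banach space counterpart of their determinant inequality [LY, §3].

Linear approximation cannot use more than two derivatives, so we approximate the feedback constraint by its full Taylor polynomial. The difficulty is that semialgebraic estimates have a cost at each of infinitely many scales. At scale $e^{-t}$ we use blocks of about $t(\log t)^2$ iterates, described by only $O((\log t)^2)$ input variables. The excess cost per iterate is then $O((\log t)^{-2})$, which is summable along a geometric sequence of values of $t$.

## 2. Quoted results

### Entropy structures

Let $g$ be a continuous map of a compact metric space. Let $B_n(x,\varepsilon)$ be its Bowen balls, and let $s_n(Z,\delta)$ be the largest size of an $(n,\delta)$-separated subset of $Z$. The Newhouse local entropy of an ergodic measure $\nu$ is
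$$h^{\rm loc}(g,\nu,\varepsilon)=\lim_{a\uparrow1}\ \inf_{\nu(F)>a}\ \lim_{\delta\to0}\ \limsup_n\frac1n\log\sup_{x\in F}s_n\big(F\cap B_n(x,\varepsilon),\delta\big).$$
It is extended to invariant measures by integrating over the ergodic decomposition.

Entropy structures [D] are certain nondecreasing sequences $(h_j)$ of nonnegative functions on the invariant measures, converging to $h$. For a map $f$ of finite topological entropy we need only the following facts. They come from [BD, D, B09, B11] and are collected, for noninvertible maps, in [B12, §2].

* **(E1)** For $p\ge1$ and $\varepsilon_j\downarrow0$, the functions $h-\frac1p h^{\rm loc}(f^p,\cdot,\varepsilon_j)$ form an entropy structure of $f$. If $(h_j)$ and $(h'_j)$ are entropy structures, then for all $i$ and $\gamma>0$ there is $j$ with $h_j\ge h_i'-\gamma$.
* **(E2)** Let $\psi\ge0$ be affine and upper semicontinuous. If $\lim_j\limsup_{\nu\to\mu}(\psi+h-h_j)(\nu)\le\psi(\mu)$ for every $\mu$, then there is a symbolic extension with $h^\pi=h+\psi$.
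* **(E3)** $h^*(f)=\lim_j\sup_\mu(h-h_j)(\mu)$.

### Semialgebraic sets

A semialgebraic map on a subset of $\mathbb R^j$ is $C^1$ on an open subset of full measure in its domain. We also use the following consequence of effective quantifier elimination and the Oleinik–Petrovsky–Thom–Milnor bound [BPR, Theorem 14.16 and Chapter 7].

* **(SA)** Suppose a set is defined by a prenex formula over $\mathbb R$ with at most $\omega$ quantifier blocks, at most $n$ variables in total, and at most $n$ polynomials of degree at most $\omega$. Then it has at most $\exp(Cn^C)$ connected components, where $C$ depends only on $\omega$.

## 3. Volumes and finite-rank approximation

Every finite-dimensional normed space has an *Auerbach basis*: a basis of unit vectors whose coordinate functionals have norm one. We extend these functionals by Hahn–Banach when needed.

For a bounded operator $A$ between Banach spaces, put $\Delta_0(A)=1$ and, as in [GQ],
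$$\Delta_j(A)=\sup\big|\det(\varphi_a(Av_b))_{a,b=1}^j\big|.$$
The supremum is over vectors $v_b$ and functionals $\varphi_a$ of norm at most one. The function $\Delta_j$ is norm-continuous, and $\Delta_j(A)\le j!\|A\|^j$. Between Euclidean spaces, $\Delta_j(A)=\|\wedge^jA\|$ is the product of the $j$ largest singular values.

**Lemma 1.** *Let $k\ge1$ and $J=\max_{0\le j\le k}\Delta_j$.*

* *(a) Each $\Delta_j$, and hence $J$, is submultiplicative.*
* *(b) $J(A+B)\le4^kJ(A)J(B)$.*
* *(c) If $\varepsilon>0$ and $\Delta_k(A)\le\varepsilon^k$, then $\|A-R\|\le2\varepsilon$ for some $R$ of rank less than $k$.*

*Proof.* (a) Consider $\det(\varphi_a(ABv_b))$. It vanishes if the $Bv_b$ are dependent. Otherwise take an Auerbach basis $(e_c)$ of their span. The determinant equals $\det(\varphi_a(Ae_c))\det(e_c^*(Bv_b))$.

(b) The determinant of a sum of two $j\times j$ matrices is a signed sum of at most $4^j$ products of a minor of the first with the complementary minor of the second.

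(c) Let $j<k$ be maximal with $\Delta_j(A)\ge\varepsilon^j$. Then $\Delta_{j+1}(A)\le\varepsilon\Delta_j(A)$. If $j=0$, take $R=0$. Otherwise choose a matrix $Q=(\varphi_a(Av_b))$ with $|\det Q|\ge\Delta_j(A)/2$, and set
$$Rv=\sum_{a,b}(Q^{-1})_{ba}\,\varphi_a(Av)\,Av_b .$$
Border $Q$ using one more unit vector $v$ and one more unit functional $\varphi$. By Schur's formula the new determinant is $\det Q\cdot\varphi(Av-Rv)$. Hence $\|A-R\|\le2\varepsilon$. ∎

**Lemma 2.** *There is $k$ such that $\sup_K\Delta_j(Df^n)\to0$ exponentially for each $j\ge k$. There are $C_0,\eta>0$ such that for all $x\in K$ and $n\ge1$,*
$$Df^n(x)=R+S,\qquad \operatorname{rank}R\le k,\qquad\|S\|\le C_0e^{-\eta n}.\tag{2}$$

*Proof.* Increase $\theta$ slightly. By compactness, the number $M_0$ of balls in (Q) can then be taken independent of $x$. So $A=Df^{np_0}(x)$ maps the unit ball into $M_0^n$ balls of radius $\theta^n$.

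A matrix $(\varphi_a(Av_b))$ therefore maps the $\ell^1$ unit ball of $\mathbb R^j$, of volume $2^j/j!$, into $M_0^n$ cubes of side $2\theta^n$. Thus $\Delta_j(A)\le j!(M_0\theta^j)^n$. Choose $k$ with $M_0\theta^k<1$ and apply Lemma 1(a) and (c). ∎

Fix this $k$ and the corresponding $J$. Define
$$\Sigma_p(\mu)=\frac1p\int\log J(Df^p)\,d\mu,\qquad\Sigma^+=\lim_p\Sigma_p=\inf_p\Sigma_p,\qquad\Lambda(f)=\lim_p\frac1p\sup_K\log J(Df^p).$$
The limits exist by subadditivity. By Lemma 2 they do not change if $k$ is increased. Each $\Sigma_p$ is continuous and affine, so $\Sigma^+$ is nonnegative, affine and upper semicontinuous. Since the growth rate of $\Delta_j$ is the sum of the first $j$ Lyapunov exponents, this agrees with the usual meaning of $\Sigma^+$.

**Until Section 8, fix $p$ with $C_0e^{-\eta p}\le1/10$, and put $g=f^p$.** Constants may depend on $g$, except that $c_k$ depends only on $k$.

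For a map $\phi$ on a convex open set, let $|\phi|_r$ be the maximum of the sup norms of $D\phi,\dots,D^{r_0}\phi$ and the $\alpha$-Hölder constant of $D^{r_0}\phi$. The chain rule gives a constant $C_r\ge1$ with
$$|\psi\circ\phi|_r\le C_r|\psi|_r\max(1,|\phi|_r)^{r_0+1}.\tag{3}$$

**Lemma 3.**

* *(a) There is $L\ge2$ such that, for all $x\in K$ and $m\ge1$, the map $g^m$ is defined on $B(x,L^{-m})$ and satisfies $|g^m|_r\le L^m$ there.*
* *(b) There is $d_K$ such that, for $0<\rho\le1/2$, the set $K$ is covered by at most $\rho^{-d_K}$ sets of diameter at most $\rho$. In particular $h_{\rm top}(f|_K)<\infty$.*

*Proof.* (a) By compactness, there are $\rho_*>0$ and $L_0\ge1$ with $|g|_r\le L_0$ on every ball $B(x,\rho_*)$, $x\in K$. Take $L=\max(2,\rho_*^{-1},C_rL_0^{r_0+1})$, and apply (3) inductively to $g^m\circ g$.

(b) This is Mañé's argument [M]. Let $Z\subset K$ have diameter at most $\rho$, let $x\in Z$, and write $Dg(x)=R+S$ as in (2). For small $\rho$, the set $g(Z)$ lies within distance $\rho/5$ of $g(x)+R(\bar B(0,\rho))$. The latter set is covered by a bounded number of sets of diameter $\rho/10$. So $g(Z)$ is covered by a bounded number of sets of diameter $\rho/2$.

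Since $g(K)=K$, iteration gives the covering bound. Entropy is finite because $f|_K$ is Lipschitz. ∎

## 4. Approximate solutions of the linearized equation

For $y\in K$, let $q_n(y,u)$ be the supremum of the dimensions of linear spaces of sequences $(v_0,\dots,v_n)\in E^{n+1}$ all of whose elements satisfy
$$v_0=v_n=0,\qquad\sum_{i<n}\|v_{i+1}-Dg(g^iy)v_i\|^2\le e^{-2u}\sum_{i\le n}\|v_i\|^2.\tag{4}$$
This is nonincreasing in $u$. Concatenating sequences gives
$$q_{n+n'}(y,u)\ge q_n(y,u)+q_{n'}(g^ny,u).\tag{5}$$
Define
$$\operatorname{def}_n(y)=\sum_{i<n}\log J(Dg(g^iy))-\log J(Dg^n(y)).$$
By Lemma 1(a), this is nonnegative and nondecreasing in $n$.

**Proposition 4.** *Put $u_0=\log(16kL)$. Then $q_n(y,u)\le kn$ for $u\ge u_0$. There are constants $c_k$ and $C_g$, independent of $n$ and $y$, such that*
$$\int_{u_0}^\infty\big(q_n(y,u)-k\big)^+du\le\operatorname{def}_n(y)+c_kn+C_g .$$

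*Proof.* Write $A_i=Dg(g^iy)=R_i+S_i$ as in (2). Then $\|S_i\|\le1/10$ and $\|R_i\|\le2L$.

Give $E^n=\{(v_1,\dots,v_n)\}$ the norm $(\sum\|v_i\|^2)^{1/2}$, and interpret the zeroth coordinate as $0$. Define
$$(\mathcal Rv)_{i+1}=R_iv_i,\qquad(\mathcal Sv)_{i+1}=S_iv_i,\qquad\mathcal G=(I-\mathcal S)^{-1}.$$
Then $\|\mathcal G\|\le2$.

Let $W_{i+1}=R_i(E)$ and $W=W_1\times\dots\times W_n$. Auerbach bases of the $W_i$ give $W$ a Euclidean norm $|\cdot|_2$, within a factor $\sqrt k$ of its original norm. Consider
$$T=I-\mathcal R\mathcal G:W\to W.$$
This operator is block triangular with identity diagonal blocks, so $\det T=1$. Let $\tau_1\ge\tau_2\ge\cdots$ be the singular values of $T^{-1}$.

*Step 1: all the singular values.* Put $Y_iw=(\mathcal Gw)_i$. The block rows of $T$ are
$$T_{i+1}w=w_{i+1}-(A_i-S_i)Y_iw .$$
The maps $w\mapsto w_{i+1}$, $Y_i$, $S_i$, and the extended coordinate map from $E$ to Euclidean $W_{i+1}$, all have norm at most $2\sqrt k$. By Lemma 1, $J(T_{i+1})/J(A_i)$ is bounded in terms of $k$ alone.

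Since $\det T=1$, the sum of $\log^+$ of the singular values is the same for $T$ and $T^{-1}$. Each $T_i$ has rank at most $k$, so $\det(I+T_iT_i^*)\le2^kJ(T_i)^2$. The Hadamard–Fischer inequality gives
$$\sum_j\log^+\tau_j\le\tfrac12\log\det(I+TT^*)\le\tfrac12\sum_{i=1}^n\log\det(I+T_iT_i^*)\le\sum_{i<n}\log J(A_i)+c_kn.\tag{6}$$

*Step 2: the first $k$ singular values.* Put $S^{(i)}=S_{i-1}\cdots S_0$. Given $z\in E$, set $z_i=Dg^i(y)z$ and $w_{i+1}=R_iz_i$. Since $z_{i+1}=S_iz_i+w_{i+1}$, we have
$$z_i=S^{(i)}z+Y_iw,\qquad (Tw)_{i+1}=R_iS^{(i)}z .$$
The operator $\mathcal X:z\mapsto(R_iS^{(i)}z)_{i<n}\in W$ has norm at most $4L\sqrt k$, and
$$Dg^n(y)=S^{(n)}+Y_nT^{-1}\mathcal X.$$
By Lemma 1,
$$\log J(Dg^n(y))\le\sum_{j\le k}\log^+\tau_j+C_g.\tag{7}$$

*Step 3: the remaining singular values.* Let $v$ satisfy (4) with $u\ge u_0$. Put $w=\mathcal Rv$ and $\chi=(I-\mathcal S-\mathcal R)v$, so that $\|\chi\|\le e^{-u}\|v\|$.

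From $v=\mathcal G(w+\chi)$ we get $\|v\|\le4\|w\|$. Also $Tw=\mathcal R\mathcal G\chi$. Hence
$$|Tw|_2\le16kLe^{-u}|w|_2=e^{u_0-u}|w|_2 .$$
The map $v\mapsto w$ is injective on any linear space of such sequences. Therefore $q_n(y,u)\le\dim W\le kn$, and at least $q_n(y,u)$ of the $\tau_j$ are at least $e^{u-u_0}$. Integrating in $u$,
$$\int_{u_0}^\infty(q_n(y,u)-k)^+du\le\sum_{j>k}\log^+\tau_j .$$
Now apply (6) and (7). ∎

## 5. A covering lemma for polynomial equations

The next lemma is in the spirit of Vitushkin's variations and Yomdin's quantitative Sard theorem [YC]. We need its explicit dependence on the number of variables.

**Lemma 5.** *Let $P:\mathbb R^d\to\mathbb R^d$ be polynomial of degree at most $r_0$. Let $H\ge1$, and let $0\le q\le d$ be an integer. The set*
$$X=\{w\in[-H,H]^d:\ |P(w)|_\infty\le1,\ DP(w)\text{ has at most }q\text{ singular values}<1\}$$
*is covered by $\exp(Cd^C)H^q$ unit cubes, where $C$ depends only on $r_0$.*

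*Proof.* In this proof $\Gamma$ denotes bounds of the form $\exp(Cd^C)$.

The set $X$ is compact. Its last defining condition says that there is a $d\times(d-q)$ matrix $Q$ with orthonormal columns such that $|DP(w)Q\xi|_2^2\ge|\xi|_2^2$ for all $\xi$. So $X$ is defined with two quantifier blocks and $O(d^2)$ variables and polynomials of bounded degree.

*Step 1: projections.* Let $I\subset\{1,\dots,d\}$ have $j$ elements, and let $\pi_I$ be the coordinate projection. We claim that
$$\operatorname{vol}_j(\pi_IX)\le\Gamma H^q.\tag{8}$$
This is clear for $j\le q$, so assume $j>q$.

For $y\in\pi_IX$, let $\sigma(y)$ be the lexicographically least point of $X\cap\pi_I^{-1}(y)$. The graph of $\sigma$ is defined with boundedly many quantifier blocks and $O(d^2)$ variables and polynomials of bounded degree. Let $O\subset\pi_IX$ be an open set of full measure on which $\sigma$ is $C^1$. Put
$$\Psi=(\sigma/H,\ P\circ\sigma):\pi_IX\to[-1,1]^{2d}.$$

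Since $\pi_I\sigma$ is the identity, $|D\sigma\,\xi|_2\ge|\xi|_2$ on $O$. So all $j$ singular values of $D\Psi$ are at least $1/H$.

There is a subspace of codimension $q$ on which $DP(\sigma(y))$ does not decrease lengths. It meets the range of $D\sigma(y)$ in dimension at least $j-q$. So at least $j-q$ singular values of $D\Psi$ are at least $1$. By the Cauchy–Binet formula,
$$H^{-q}\le\sum_{I'\subset\{1,\dots,2d\},\ |I'|=j}|\det D(\pi_{I'}\Psi)|\qquad\text{on }O.$$

A point of $O$ where $\det D(\pi_{I'}\Psi)\neq0$ is isolated in its fibre of $\pi_{I'}\Psi$. By (SA), each fibre has at most $\Gamma$ such points. The area formula gives $\int_O|\det D(\pi_{I'}\Psi)|\le2^j\Gamma$. Summing over the at most $4^d$ sets $I'$ proves (8).

*Step 2: a grid.* For $a$ uniformly distributed in $[0,1)^d$, the expected number of points of $\pi_IX\cap(\pi_Ia+\mathbb Z^I)$ is $\operatorname{vol}_{|I|}(\pi_IX)$. By (8) we can therefore choose $a$ so that at most $\Gamma H^q$ of the planes
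$$\pi_I^{-1}(y),\qquad I\subset\{1,\dots,d\},\quad y\in\pi_Ia+\mathbb Z^I,$$
meet $X$. Here $I=\varnothing$ gives $\mathbb R^d$ itself. By (SA), the sections of $X$ by these planes have at most $\Gamma H^q$ components in total.

Suppose a closed unit cube of the grid $a+\mathbb Z^d$ meets $X$. Choose a face of least dimension that meets $X$, allowing the cube itself. The intersection of this face with $X$ is compact and lies in the relative interior of the face. It is therefore open and closed in the section of $X$ by the plane of the face. So the cube contains a whole component of one of the sections above.

Each component is contained in at most $2^d$ cubes. Hence at most $\Gamma H^q$ cubes meet $X$. ∎

## 6. The symbolic model at one scale

For $Z\subset K$ put $\operatorname{diam}_nZ=\max_{0\le i\le n}\operatorname{diam}g^iZ$. Let $\mathcal N_n(Z,\delta)$ be the least number of subsets with $\operatorname{diam}_n\le\delta$ needed to cover $Z$.

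Fix $0<\kappa<(r-1)/(r+3)$, and put
$$\beta=r-1-(r+3)\kappa>0,\qquad m(t)=\Big\lfloor\frac{\alpha\kappa^2t}{2\log L}\Big\rfloor,\qquad N(t)=\lceil(\log t)^2\rceil,\qquad n(t)=m(t)N(t).$$

**Proposition 6.** *There are $t_*$ and $C_*$ with the following property. Let $t\ge t_*$, let $n=n(t)$, and let $q\ge0$ be an integer. Suppose $Z\subset K$ satisfies $\operatorname{diam}_nZ\le e^{-t}$, and $q_n(y,\beta t)\le q$ for all $y\in Z$. Then*
$$\log\mathcal N_n\big(Z,e^{-(1+\kappa)t}\big)\le\kappa(1+\kappa)\,t\,q+C_*t .$$

*Proof.* Write $m=m(t)$ and $N=N(t)$. All constants, and the meaning of "large $t$", are independent of $Z$ and $q$. Now $\Gamma$ denotes bounds of the form $\exp(CN^C)$, with $C$ independent of $t$. Thus
$$\Gamma=e^{o(t)},\qquad L^m\le e^{\alpha\kappa^2t/2}.\tag{9}$$
We use the scales
$$\ell=e^{-\kappa t},\quad\rho=e^{-(1-\kappa)t},\quad\delta=e^{-(1+\kappa^2)t},\quad s=e^{-(\beta+\kappa)t},\quad\zeta=e^{-2rt/\alpha}.$$
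They satisfy
$$\rho/\delta=e^{\kappa(1+\kappa)t},\qquad s=e^{3\kappa t}\rho^{r-1},\qquad s\delta\ge e^{\kappa t}\rho^r,\qquad\zeta\le\zeta^\alpha\le\min(\delta,s,\rho^r).\tag{10}$$

*Step 1: an incrementally stable control system.* Fix $x\in Z$ and put $x_i=g^{im}x$. For $0\le i<N$, write $Dg^m(x_i)=R_i+S_i$ as in (2). On the open unit ball $\mathbb B$ of $E$ define
$$G_i(v)=\ell^{-1}\big(g^m(x_i+\ell v)-x_{i+1}\big)-R_iv .$$
This is well defined because $\ell\le L^{-m}$. We have $G_i(0)=0$ and $DG_i(0)=S_i$. Lemma 3(a) gives
$$|G_i|_r\le\lambda:=C_0e^{-\eta pm}+L^m\ell^\alpha .$$
The number $\lambda$ decays exponentially in $t$. Hence there is an integer $b\ge1$, independent of $t$, such that for large $t$,
$$\lambda\le\tfrac12,\qquad\lambda^b\le\zeta,\qquad b<N,\qquad\|R_i\|\le2L^m .$$

Let $W_{i+1}=R_i(E)$ and $W=W_1\times\dots\times W_N$, with norm $|w|=\max_i\|w_i\|$. Auerbach bases identify $W$ with $\mathbb R^d$, where $d\le kN$ and $|w|_\infty\le|w|\le k|w|_\infty$.

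For an initial state $z\in\mathbb B$ and an input $w\in W$ with $|w|<1/2$, define $V_i=V_i(z,w)$ by
$$V_0=z,\qquad V_{i+1}=G_i(V_i)+w_{i+1}.$$
These states remain in $\mathbb B$. Since $G_i$ is $\lambda$-Lipschitz, they satisfy the incremental input-to-state estimate
$$\|V_i(z,w)-V_i(z',w')\|\le\lambda^i\|z-z'\|+2|w-w'|.\tag{11}$$

Every orbit from $Z$ is a trajectory of this system. Indeed, for $y\in Z$ put
$$v_i(y)=\ell^{-1}(g^{im}y-x_i),\qquad w_{i+1}(y)=R_iv_i(y).$$
Then $\|v_i(y)\|\le\rho$ and $v_{i+1}(y)=G_i(v_i(y))+w_{i+1}(y)$. It follows that $|w(y)|\le2\rho$ and $v_i(y)=V_i(v_0(y),w(y))$.

*Step 2: the initial state and the feedback equation.* By Lemma 3(b), $Z$ splits into at most $(\ell\zeta)^{-d_K}=e^{O(t)}$ pieces on each of which $v_0$ varies by at most $\zeta$. Fix a piece $Z'$ and a point $z\in v_0(Z')$. Abbreviate $V_i(w)=V_i(z,w)$. By (11),
$$\|v_i(y)-V_i(w(y))\|\le\zeta\qquad(y\in Z').\tag{12}$$
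Define a map $F$ from $\{w\in W:|w|<1/2\}$ to $W$ by
$$F(w)_{i+1}=w_{i+1}-R_iV_i(w).$$
By (12), $|F(w(y))|\le2L^m\zeta$ for $y\in Z'$.

Each $V_i$ is obtained by composing at most $N$ maps $(v,w)\mapsto(G_j(v)+w_{j+1},w)$. Each of these has $|\cdot|_r\le2$ for the maximum norm on the product. Applying (3), always with a single map as the inner factor, gives $|V_i|_r\le C^N$. So $|F|_r\le\Gamma L^m$.

Let $P$ be the Taylor polynomial of $F$ at $0$ of degree $r_0$. By Taylor's theorem, (9) and (10), every $w=w(y)$ with $y\in Z'$ satisfies, for large $t$,
$$|P(w)|\le\Gamma L^m\rho^r\le s\delta,\qquad\|DP(w)-DF(w)\|\le\Gamma L^m\rho^{r-1}\le s.\tag{13}$$

*Step 3: nondegeneracy.* We claim that for $y\in Z'$ and $w=w(y)$, the matrix $DP(w)$ has at most $q+kb$ singular values less than $s$.

Suppose not. The conditions $\xi_i=0$ for $i>N-b$ have codimension at most $kb$. So there is a subspace $\Xi\subset W$ with $\dim\Xi>q$ on which these conditions hold and $|DP(w)\xi|_2\le s|\xi|_2$. By (13), $|DF(w)\xi|\le\Gamma s|\xi|$ on $\Xi$.

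For $\xi\in\Xi$ put $a_i=DV_i(w)\xi$. Then
$$a_0=0,\qquad a_{i+1}=DG_i(V_i(w))a_i+\xi_{i+1}.$$
Since $\|DG_i\|\le\lambda\le1/2$ and the last $b$ inputs vanish,
$$\|a_i\|\le2|\xi|,\qquad\|a_N\|\le2\lambda^b|\xi|\le2s|\xi|,\qquad|\xi|\le2\max_{i<N}\|a_i\|.\tag{14}$$
Moreover $Dg^m(g^{im}y)=DG_i(v_i(y))+R_i$. Therefore
$$a_{i+1}-Dg^m(g^{im}y)a_i=(DF(w)\xi)_{i+1}+\big[DG_i(V_i(w))-DG_i(v_i(y))\big]a_i .\tag{15}$$
By (12), the last term has norm at most $\zeta^\alpha|\xi|$. So (15) has norm at most $\Gamma s|\xi|$.

Fill in the intermediate times by setting
$$\hat a_{im+j}=Dg^j(g^{im}y)a_i\quad(0\le i<N,\ 0\le j<m),\qquad\hat a_n=0 .$$
This sequence vanishes at both ends. It solves the linearized equation exactly, except at the $N$ steps ending at multiples of $m$. By (14) and (15),
$$\Big(\sum_{j<n}\|\hat a_{j+1}-Dg(g^jy)\hat a_j\|^2\Big)^{1/2}\le\Gamma s|\xi|\le2\Gamma s\Big(\sum_j\|\hat a_j\|^2\Big)^{1/2}.$$
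For large $t$ we have $2\Gamma s\le e^{-\beta t}$. The linear map $\xi\mapsto\hat a$ is injective by (14). Hence $q_n(y,\beta t)\ge\dim\Xi>q$, a contradiction.

*Step 4: quantizing the input.* Apply Lemma 5 to the polynomial $w\mapsto P(\delta w)/(s\delta)$, with $H=2\rho/\delta$ and with $\min(d,q+kb)$ in place of $q$. (If $d=0$, there is only one input.) By (13) and Step 3, the inputs $w(y)$, $y\in Z'$, lie in at most
$$\Gamma(\rho/\delta)^{q+kb}=\exp\big(\kappa(1+\kappa)tq+O(t)\big)$$
cubes of side $\delta$.

Suppose $y,y'\in Z'$ have inputs in the same cube. By (11), $\|v_i(y)-v_i(y')\|\le\zeta+2k\delta\le3k\delta$ for all $i\le N$. By Lemma 3(a) and (9), for every $0\le j\le n$ and large $t$,
$$\|g^jy-g^jy'\|\le3kL^m\ell\delta=3kL^me^{-(1+\kappa+\kappa^2)t}\le e^{-(1+\kappa)t}.$$
Multiplying by the $e^{O(t)}$ choices of $Z'$ completes the proof. ∎

## 7. Summing over the scales

Put $\vartheta=(1+\kappa)^2/\beta$. Then $\vartheta\to1/(r-1)$ as $\kappa\to0$.

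**Proposition 7.** *There is $\varepsilon>0$ such that for each $\delta>0$ there is $C_\delta$ with the following property. For all $n$ and $B$, if $Z\subset K$ satisfies $\operatorname{diam}_nZ\le2\varepsilon$ and $\operatorname{def}_n\le B$ on $Z$, then*
$$\log\mathcal N_n(Z,\delta)\le\vartheta(B+c_kn)+n+C_\delta .$$

*Proof.* Put $t_j=(1+\kappa)^jt_0$ for $j\ge-1$, and $n_j=n(t_j)$. Choose $t_0\ge t_*$ so large that $\beta t_{-1}\ge u_0$ and
$$\sum_{j\ge0}\frac{C_*t_j+\log(kn_j+1)}{n_j}\le1.\tag{16}$$
This is possible because the $j$th term is $O\big((\log t_0+j\log(1+\kappa))^{-2}\big)$. Put $\varepsilon=e^{-t_0}/2$. Given $\delta$, choose $j_*\ge1$ with $e^{-t_{j_*}}\le\delta$.

First suppose that $n$ is a multiple of $n_0n_1\cdots n_{j_*-1}$. Split $Z$ into classes according to the values of all the integers
$$q_{j,i}=q_{n_j}(g^{in_j}y,\beta t_j)\in[0,kn_j],\qquad0\le j<j_*,\quad0\le i<n/n_j .$$
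There are at most $\prod_{j<j_*}(kn_j+1)^{n/n_j}$ classes. Fix a class $Z'$ and a point $y\in Z'$.

Suppose $Z''\subset Z'$ has $\operatorname{diam}_nZ''\le e^{-t_j}$. Apply Proposition 6 to each set $g^{in_j}Z''$, pull the covers back to $Z''$, and take their common refinement. By (5), $\sum_iq_{j,i}\le q_n(y,\beta t_j)$. Hence
$$\log\mathcal N_n(Z'',e^{-t_{j+1}})\le\kappa(1+\kappa)t_j\,q_n(y,\beta t_j)+C_*t_j\,n/n_j .$$
Applying this successively for $j=0,\dots,j_*-1$ gives
$$\log\mathcal N_n(Z',\delta)\le\sum_{j<j_*}\kappa(1+\kappa)t_j\,q_n(y,\beta t_j)+n\sum_{j<j_*}C_*t_j/n_j .$$

Now $\kappa(1+\kappa)t_j=\vartheta(\beta t_j-\beta t_{j-1})$, and $q_n(y,\cdot)$ is nonincreasing. By Proposition 4, the first sum is at most
$$\vartheta\int_{\beta t_{-1}}^{\beta t_{j_*}}q_n(y,u)\,du\le\vartheta\big(B+c_kn+C_g+k\beta t_{j_*}\big).$$
By (16), the second sum plus the logarithm of the number of classes is at most $n$. This proves the claim for such $n$.

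For general $n$, let $n'\le n$ be the largest multiple of $n_0\cdots n_{j_*-1}$. Then $\operatorname{def}_{n'}\le B$ on $Z$. Refine the cover for $n'$ by a fixed $\delta$-cover of $K$ at each of the boundedly many times $n',\dots,n$. This only changes $C_\delta$. ∎

## 8. Proofs of the theorems

Fix an entropy structure $(h_j)$ of $(K,f)$. The results of Section 2 apply by Lemma 3(b).

**Proposition 8.** *For every $\gamma>0$ and every sufficiently large $p$, there is $j$ such that, on all invariant measures,*
$$h-h_j\le\frac{\Sigma_p-\Sigma^+}{r-1}+\gamma.\tag{17}$$

*Proof.* Take $g=f^p$, $\kappa$ and $\varepsilon$ as above, and let $\nu$ be ergodic for $g$. By the Birkhoff and Kingman theorems, $\operatorname{def}_n/n$ converges $\nu$-almost everywhere to
$$e(\nu)=\int\log J(Dg)\,d\nu-\lim_n\frac1n\int\log J(Dg^n)\,d\nu .$$
By Egorov's theorem, the convergence is uniform on sets $F$ of measure arbitrarily close to one. Apply Proposition 7 to the intersections of $F$ with Bowen balls of radius $\varepsilon$. A set of Bowen diameter at most $\delta/2$ contains at most one point of a $\delta$-separated set. Therefore
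$$h^{\rm loc}(g,\nu,\varepsilon)\le\vartheta(e(\nu)+c_k)+1 .$$

Let $\mu$ be $f$-invariant, and integrate over its ergodic decomposition for $g$. By bounded convergence,
$$\frac1p\,h^{\rm loc}(f^p,\mu,\varepsilon)\le\vartheta\big(\Sigma_p(\mu)-\Sigma^+(\mu)\big)+\frac{\vartheta c_k+1}p .$$

We have $0\le\Sigma_p-\Sigma^+\le\sup_K\log J(Df)$ for all $p$. So we can choose $\kappa$, independently of $p$, such that replacing $\vartheta$ by $1/(r-1)$ in the first term costs at most $\gamma/3$. Since $c_k$ does not depend on $p$, the second term is at most $\gamma/3$ for large $p$. Finally apply (E1) with error $\gamma/3$. ∎

**Proof of Theorem A.** Put $\psi=\Sigma^+/(r-1)$. By (17) and the continuity of $\Sigma_p$,
$$\lim_j\limsup_{\nu\to\mu}(\psi+h-h_j)(\nu)\le\frac{\Sigma_p(\mu)}{r-1}+\gamma$$
for all large $p$. Let $p\to\infty$ and then $\gamma\to0$. By (E2), there is a symbolic extension with $h^\pi=h+\psi$.

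The entropy function of a subshift is upper semicontinuous on its compact space of invariant measures. Its maximum over the fibres of the continuous map $\pi_*$ is therefore upper semicontinuous as well. This gives (1).

Finally, (17), (E3) and $\Sigma^+\ge0$ give $h^*\le\Lambda(f)/(r-1)$. ∎

**Proof of Theorem B.** Embed $M$ smoothly in a Euclidean space, and let $\Pi$ be the nearest-point retraction of a tubular neighbourhood. Apply Theorem A to $f\circ\Pi$ on $K=\bigcap_nf^n(M)$.

For $x\in K$, the derivative $D(f\circ\Pi)^n(x)$ is the orthogonal projection onto $T_xM$ followed by $Df^n(x)$. It has the same nonzero singular values as $Df^n(x)$. So $\Sigma^+$ is unchanged, and $\limsup_p\sup_\mu\Sigma_p(\mu)\le\Lambda(f)$. Local entropies are the same on $M$ and on $K$, because the sets $F$ in their definition can be taken inside $K$.

Ruelle's inequality $h\le\Sigma^+$ and the variational principle give $h_{\rm top}(f)\le\Lambda(f)$. Hence
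$$h_{\rm sex}(f)\le\sup_\mu h^\pi(\mu)\le h_{\rm top}(f)+\frac{\Lambda(f)}{r-1}\le\frac r{r-1}\Lambda(f)\le\frac r{r-1}\dim M\cdot R(f).$$

Ruelle's inequality also gives $h-h_j\le\Sigma^+$. As in [B12], we combine this with the previous estimate. Adding it to $r-1$ times (17) yields
$$r(h-h_j)\le\Sigma_p+(r-1)\gamma .$$
Apply (E3), and let $p\to\infty$ and $\gamma\to0$. This gives $h^*(f)\le\Lambda(f)/r$. ∎

**Proof of Theorem C.** Theorem A applies for every $r$, so $h^*=0$. By (E3), $h_j\to h$ uniformly. Then (E2) with $\psi=0$ gives a principal symbolic extension. Thus $h=h^\pi$ is upper semicontinuous, and $h(\mu)+\int\varphi\,d\mu$ attains its maximum for every continuous $\varphi$.

In case (a), the time-$\tau$ map is defined and $C^\infty$ near the invariant set [HV, Chapter 2]. By the variational equation, its derivative maps the unit ball to a bounded, uniformly Lipschitz family of functions. It is therefore compact, by the Arzelà–Ascoli theorem.

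In case (b), let $A$ be the Stokes operator and take $E=D(A^{7/8})$. The nonlinearity is a bounded quadratic map from $E$ to $L^2$, so the time-one map is $C^\infty$ on $E$. Its derivative is compact by parabolic smoothing [He, Chapter 3]. The global attractor is invariant, closed, and bounded in $D(A)$ [T], so it is compact in $E$.

Thus (Q) holds in both cases. ∎
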